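\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{theorem}

\newcommand{\bG}{\mathbb G}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fbar}{\overline{\mathbb F}_q}
\newcommand{\Kbar}{\overline K}
\newcommand{\hhat}{\widehat h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\wt}{wt}

\title{A Mordell-Lang theorem of infinite rank for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a uniform Mordell-Lang theorem for the infinite rank modules $\phi_a(L^g)$, where $\phi$ is a Drinfeld module over a global function field, $L$ is any finite separable extension, and $a$ has large degree. This gives a uniform Bombieri-Lang statement for the division covers of every subvariety of $\bG_a^g$. The proof combines Wronskians with the Sato-Tate law for $\phi$.
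\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about rational points on varieties of higher dimension comes from the following result of \cite{Faltings}.

\begin{theorem}[Faltings]
Let $X$ be a closed subvariety of an abelian variety over a number field $L$. Then $X(L)$ is covered by finitely many translates of abelian subvarieties contained in $X$.
\end{theorem}

The proof depends on the finite rank of the Mordell-Weil group. The Bombieri-Lang conjecture predicts that rational points are scarce on every variety of general type, whether or not they lie in a group of finite rank. By Caporaso, Harris and Mazur \cite{CHM}, it also predicts bounds which are uniform in families.

Denis \cite{Denis-conj} conjectured an analog of Faltings' theorem for finite rank submodules of $\bG_a^g$ under the action of a Drinfeld module $\phi$. Scanlon \cite{Scanlon} proved the torsion case; see \cite{BNS, MMA} for recent work on that case. Ghioca \cite{G1, G2} obtained results when $\phi$ does not descend to a global field. Over a global field, Ghioca and Tucker \cite{GT} treated modules of rank one by the method of Skolem and Chabauty.

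The analogy with abelian varieties has a gap which Denis' conjecture does not address. By a theorem of Poonen \cite{Poonen}, the module of rational points of $\phi$ over a global field has \emph{infinite} rank. A statement about finite rank submodules therefore does not control the rational points of a variety. In this paper we close the gap by replacing finite rank with divisibility. We show (Theorem~\ref{main}) that if $\deg a$ is large in terms of the degree of $V\subset\bG_a^g$, then the Mordell-Lang conclusion holds for the intersection of $V$ with the whole module $\phi_a(L^g)$. The same $a$ works for every finite separable extension $L$ of the ground field, and the number of cosets is bounded independently of $V$.

Equivalently, we describe the rational points of the finite \'etale cover $\phi_a^{-1}(V)$ of $V$, in every dimension and with uniform bounds. For example, once $\deg a$ is large, the number of solutions in $L^g$ of
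$$\phi_a(x_1)\phi_a(x_2)\cdots\phi_a(x_g)=b$$
is finite, and is bounded independently of $a$ and of $b\ne0$. Denis' conjecture for finitely generated submodules of a power of $\phi$ follows at once, since such a module meets only finitely many cosets of $\phi_a(L^g)$. We also prove a height inequality of Vojta type for products of distinct Drinfeld modules (Theorem~\ref{products}), and the non-density of rational points on ramified covers $y^m=F(\phi_a(x_1),\dots,\phi_a(x_g))$ (Theorem~\ref{simple}).

The closest classical results concern Fermat equations of large exponent over function fields, where $x\mapsto x^n$ plays the role of $\phi_a$; see Voloch \cite{Voloch} and Bombieri-Mueller \cite{BM}. Denis \cite{Denis-Fermat} solved a Fermat equation attached to the Carlitz module. For the geometric Bombieri-Lang conjecture we refer to the survey \cite{Xie}. Our constants are not made explicit, and we do not treat the dynamical Mordell-Lang problem for arbitrary polynomials, which is also raised in \cite{GT}.

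Here is the idea of the proof. For abelian varieties in characteristic $p$, points divisible by a high power of $p$ satisfy differential equations, and this is the starting point of Abramovich-Voloch \cite{AV} and Hrushovski \cite{Hrushovski}. Since $\phi_a$ is separable, there are no such equations for $P=\phi_a(Q)$. However, $P$ satisfies them approximately. The top $N$ terms of $\phi_{t^\ell}(Y)$ form a combination of $N$ fixed functions with coefficients that are high $p$-th powers, and the remaining terms carry only a fraction $q^{-N}$ of the height. A Wronskian argument applied to a polynomial relation for $P$ loses only a power of $N$. The exponential gain beats the polynomial loss, and forces the relation to be additive. Finally, by Zywina's Sato-Tate law \cite{Zywina}, Galois conjugation of the $N$ fixed functions produces homotheties of $\phi$, so the relation comes from a submodule.

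Section~\ref{notation} contains the notation, the background results, and the statement of Theorem~\ref{main}. Its proof occupies Section~\ref{proofs}. Theorems~\ref{products} and \ref{simple} are proved in Section~\ref{further}.

\section{Notation and statement of the main result}
\label{notation}

\subsection{Drinfeld modules}
Let $q$ be a power of a prime $p$, let $A=\Fq[t]$, and let $K$ be a finite extension of $\Fq(t)$. Let $\Omega$ be the separable closure of $K$ in $\Kbar$, and write $\tau(x)=x^q$. We fix a Drinfeld module $\phi:A\to K\{\tau\}$ of generic characteristic and rank $r\ge1$. Thus $\phi_t$ has constant term $t$ and degree $r$ in $\tau$. It acts diagonally on $\bG_a^g$. An \emph{algebraic submodule} is a connected closed subgroup stable under $\phi(A)$.

Let $E$ be the endomorphism ring of $\phi$ over an algebraically closed field containing $K$. An endomorphism preserves the infinite set of torsion points, which lies in $\Omega$, so by interpolation $E\subset\Omega\{\tau\}$. Taking the constant term embeds $E$ in $\Omega$ (see \cite[Section 4.7]{Goss}), so $E$ is a countable commutative domain. For $\mu\in E^g$ we write $\mu(x)=\sum_i\mu_i(x_i)$. The next lemma is well known.

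\begin{lemma}
\label{submodules}
Over any algebraically closed field containing $K$, a proper closed subgroup $B\subset\bG_a^g$ stable under $\phi(A)$ lies in $\ker\mu$ for some nonzero $\mu\in E^g$.
\end{lemma}

\begin{proof}
After projecting to a minimal set of coordinates onto which $B$ does not surject, we may assume that $B$ has codimension one. The quotient map is then an additive polynomial $\lambda=\sum\lambda_i(X_i)$ with nonzero linear part. For $b\in A$ we have $\lambda\phi_b=\psi_b\lambda$ with $\psi_b$ additive, and comparing linear parts shows that $\psi_b$ has linear coefficient $b$. Hence $\psi$ is a Drinfeld module, and the $\lambda_i$ are morphisms $\phi\to\psi$, not all zero. Compose $\lambda$ with an isogeny $\psi\to\phi$.
\end{proof}

\subsection{Valuations and heights}
Let $L/K$ be a finite separable extension. We identify a place of $L$ with its valuation $w:L^\times\twoheadrightarrow\mathbb Z$, and give it the weight $\wt(w)=\deg(w)/[L:K]$, where the degree is taken over $\Fq$. The weight of a set of places is the sum of their weights. We put
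$$h(x_1,\dots,x_m)=\sum_w\wt(w)\max\{0,-w(x_1),\dots,-w(x_m)\}.$$
Omitting the $0$ gives the projective height of a nonzero vector. If $\mathfrak D_{L/K}$ is the different, we put
$$d(L)=\sum_w\wt(w)\,w(\mathfrak D_{L/K}),$$
so that $d(LL')\le d(L)+d(L')$. The canonical height of \cite{Denis-heights} satisfies $\hhat=h+O(1)$ and $\hhat(\phi_a(x))=q^{r\deg a}\hhat(x)$.

\subsection{Hyperderivatives}
Fix $z\in K$ with $K/\Fq(z)$ finite and separable. There is a unique $\Fq$-algebra homomorphism $\Omega\to\Omega[[\epsilon]]$ which is the identity modulo $\epsilon$ and sends $z$ to $z+\epsilon$. We write it as
$$x\longmapsto x(z+\epsilon)=\sum_{j\ge0}(\partial^{(j)}x)\,\epsilon^j.$$
For a place $w$ of $L$, let $\delta_w$ be the different exponent of $L/\Fq(z)$. Then $\sum_w\wt(w)\delta_w=d(L)+O(1)$.

\begin{lemma}
\label{derivatives}
Let $x\in L$. If $w(x)\ge0$, then $w(\partial^{(j)}x)\ge-2j\delta_w$. In all cases, $w(\partial^{(j)}x)\ge w(x)-j-2j\delta_w$.
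\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformizer of the completed local ring $\mathcal O_w$. One of $z$ and $1/z$ is a power series $f(\varpi)$, and $w(f'(\varpi))=\delta_w$. Our homomorphism is the substitution $\varpi\mapsto\varpi+\eta$, where $f(\varpi+\eta)-f(\varpi)$ equals $\epsilon$ or $1/(z+\epsilon)-1/z$, respectively. In either case this difference lies in $\epsilon\mathcal O_w[[\epsilon]]$. Put $\eta=\varpi^{\delta_w}\eta_1$. The difference becomes $\varpi^{2\delta_w}$ times an integral power series in $\eta_1$ whose linear coefficient is a unit. Hence $\eta\in\mathcal O_w[[\epsilon/\varpi^{2\delta_w}]]$, with no constant term. Now expand $x$ as a Laurent series in $\varpi$ and substitute.
\end{proof}

\subsection{The Sato-Tate representation}
In the skew field $\Kbar((\tau^{-1}))$ there is a series
$$U=\sum_{i\ge0}u_i\tau^{-i},\qquad u_0\ne0,\qquad\text{with}\quad\phi_tU=U\tau^r.$$
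The $u_i$ are found recursively from separable equations, so they lie in $\Omega$. Write $U^{-1}=\sum_{j\ge0}\tau^{-j}v_j$. We have $v_0u_0=1$ and $\sum_{i+j=m}(v_ju_i)^{q^i}=0$ for $m>0$, so the $v_j$ also lie in $\Omega$.

Following Yu \cite{Yu}, one defines $\rho_\infty(\sigma)=\sigma(U)\tau^{\deg\sigma}U^{-1}$ for $\sigma$ in the Weil group of $K$. Zywina \cite[Theorem 1.2]{Zywina} proved that the image of $\rho_\infty$ contains an open subgroup of the multiplicative group of the centralizer of $E$ in $\Kbar((\tau^{-1}))$. The elements of degree zero in the Weil group form the group $\cG=\Gal(\Omega/K\Fbar)$. Applying Zywina's theorem over the finite separable extensions of $K$ gives the following.

\begin{fact}
\label{homothety}
For every open subgroup $\cG'\subset\cG$ there is an $e_0\ge1$ with this property. If $b\in A$ is nonzero and $e\ge e_0+\deg b$, then some $\sigma\in\cG'$ satisfies $\sigma(U)=(1+\phi_b\phi_t^{-e})U$.
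\end{fact}

\subsection{The Denis-Mordell-Lang conjecture and infinite rank}
For finitely generated modules, Denis' conjecture for the powers of $\phi$ reads as follows.

\begin{conjecture}
\label{denis}
If $V\subset\bG_a^g$ is a closed subvariety and $\Gamma\subset\Kbar^g$ is a finitely generated $\phi$-submodule, then $V\cap\Gamma$ is a finite union of sets $(\gamma+B)\cap\Gamma$, where $\gamma\in\Gamma$ and $B$ is an algebraic submodule.
\end{conjecture}

Our main result has no hypothesis on the rank.

\begin{theorem}
\label{main}
For all $g,\Delta\ge1$ there are an integer $n$, a finite set $\mathcal B$ of algebraic submodules of $\bG_a^g$, and a number $c(L)$ for each finite separable extension $L/K$, with the following property. Let $a\in A$ have degree at least $n$, and let $V\subset\bG_a^g$ be defined over $\Kbar$ by equations of degree at most $\Delta$. Then $V\cap\phi_a(L^g)$ is covered by at most $c(L)$ translates of members of $\mathcal B$, each contained in $V$.
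\end{theorem}

\begin{cor}
\label{consequences}
Let $a$, $L$ and $V$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(i)] If $V$ contains no translate of a nonzero algebraic submodule, then the number of $L$-rational points of $\phi_a^{-1}(V)$ is bounded in terms of $\phi$, $g$, $\Delta$ and $L$ only.
\item[(ii)] If a subgroup $\Gamma\subset L^g$ has image of finite order $s$ in $L^g/\phi_a(L^g)$, then $V\cap\Gamma$ is a union of at most $s\,c(L)$ sets $(\gamma+B)\cap\Gamma$ with $\gamma\in\Gamma$ and $B\in\mathcal B$.
\end{itemize}
In particular, Conjecture~\ref{denis} holds.
\end{cor}

The integer $n$ has to depend on $\Delta$, as one sees by taking for $V$ the image under $\phi_a$ of the curve $xy=1$. Separability is also needed. The line $V:y=tx$ is not a translate of a submodule, but the identity component of $\phi_a^{-1}(V)$ becomes isomorphic to $\bG_a$ over a finite purely inseparable extension of $K$.

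\section{Proofs of the main results}
\label{proofs}

We will argue by contradiction with a sequence of counterexamples. It is convenient to treat the sequence as one point of an ultrapower with a rescaled height, as in \cite{RR} and in the theory of globally valued fields of Ben Yaacov and Hrushovski.

Fix a nonprincipal ultrafilter on $\mathbb N$, and denote ultrapowers by a star. For nonnegative elements of $\mathbb R^*$, the notations $x=O(y)$ and $x=o(y)$ mean that $x\le cy$ for some, respectively every, real $c>0$. Until the end of the proof of Proposition~\ref{free}, $L\subset\Omega^*$ is an ultraproduct of finite separable extensions of $K$, and $a\in A^*$ has infinite degree. Let
$$\cL=L\Omega\subset\Omega^*.$$
This field is the union of the fields $LK'$, with $K'/K$ finite and separable. Each $LK'$ is an ultraproduct of global fields, and $d(LK')\le d(L)+O(1)$. So places, heights, the map $\phi_a$, and the $\partial^{(j)}$ for $j\in\mathbb N$ all make sense for its elements. Unless we say otherwise, tuples have ordinary finite length and polynomials have ordinary finite degree.

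A \emph{scale} is an $H\in\mathbb R^*$ with $1+d(L)=o(H)$. Fix a scale. The \emph{norm} $\|x\|\in[0,\infty]$ of a tuple $x$ in $\cL$ is the standard part of $h(x)/H$, and the projective norm is defined in the same way. A set of places of $LK'$ is \emph{small} if its weight is $o(H)$; this condition is unchanged on enlarging $K'$. Put
\begin{align*}
k&=\{x\in\cL:\|x\|=0\},\\
\cR&=\{x\in\cL:\|x\|<\infty\text{ and the set of poles of $x$ is small}\},\\
C&=\{x\in\cL:\partial^{(j)}x=0\text{ for all }j\ge1\}.
\end{align*}
Then $k$ is a field containing $\Omega$, it is algebraically closed in $\cL$, and $\cR$ is a $k$-algebra. The field $C$ contains $x^{q^\nu}$ for all $x\in\cL$ and all infinite $\nu$, and $C\cap\Omega=\Fbar$. We denote the compositum $kC$ by $\cF$. We will use the following rules, the second of which comes from Lemma~\ref{derivatives}.
\begin{itemize}
\item[(N1)] We have $\|(x,y)\|\le\|x\|+\|y\|$. If the entries of $y$ are polynomials over $k$ of degree at most $\Delta$ in those of $x$, then $\|y\|\le\Delta\|x\|$.
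\item[(N2)] If $x$ is a tuple in $\cR$ and the entries of $y$ are hyperderivatives of those of $x$, then $y$ is a tuple in $\cR$ and $\|y\|\le\|x\|$.
\end{itemize}
The bound in (N2) does not depend on the order of differentiation. This gives the following form of the classical Wronskian criterion.

\begin{lemma}
\label{wronskian}
Let $x=(x_1,\dots,x_m)\in\cL^m$. The space of $C$-linear relations among the $x_i$ has a basis which is also an $\cL$-basis of
$$T=\Big\{c\in\cL^m:\sum_ic_i\,\partial^{(j)}x_i=0\text{ for all }j\ge0\Big\}.$$
If $x\in\cR^m$, the basis vectors can be chosen with projective norm at most $m\|x\|$.
\end{lemma}

\begin{proof}
A vector $c$ lies in $T$ exactly when $\sum c_i\,x_i(z+\epsilon)=0$. Apply $z\mapsto z+\epsilon'$, and then replace $\epsilon$ by $\epsilon-\epsilon'$. We get $\sum c_i(z+\epsilon')\,x_i(z+\epsilon)=0$, so $T$ is stable under hyperderivatives. A derivative of positive order of a vector in the reduced echelon basis of $T$ vanishes at all pivots, and so is zero. Thus this basis lies in $C^m$. Every $C$-linear relation lies in $T$, which proves the first claim. By Cramer's rule, each basis vector is proportional to a vector whose nonzero entries are, up to sign, minors of $(\partial^{(j)}x_i)$. Now apply (N1) and (N2).
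\end{proof}

For $x\in\Omega^m$ the echelon basis has entries in $C\cap\Omega$. Hence $\Omega$ and $C$ are linearly disjoint over $\Fbar$, and we may identify $\cG$ with $\Gal(C\Omega/CK)$. From now on $\cG$ acts on $C\Omega$ in this way, \emph{fixing $C$ pointwise}.

\begin{definition}
A sequence $(M_N)_{N\ge1}$ in $\cR^m$ approximates $Z\in\cR^m$ if $\|Z-M_N\|=O(q^{-N})$ and the entries of $M_N$ lie in the $C$-span of $O(N)$ elements of $\Omega$. The implied constants are independent of $N$.
\end{definition}

The next proposition is the main step.

\begin{prop}
\label{additive}
Suppose that $(M_N)$ approximates $Z$, and that the entries of $Z$ are algebraically dependent over $\cF$. Then there are a nonzero additive polynomial $\lambda\in k[X_1,\dots,X_m]$ and an open subgroup $\cG'\subset\cG$ such that
$$\lim_{N\to\infty}\|\lambda(\sigma M_N-Z)\|=0\qquad\text{for every }\sigma\in\cG'.$$
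\end{prop}

\begin{proof}
Order the monomials by degree, and then lexicographically. Let $F\in\cF[X]$ be the monic polynomial vanishing at $Z$ whose leading monomial $X^\alpha$ is least, and let $\Delta=\deg F$. Choose $\theta_1,\dots,\theta_s\in k$ such that a nonzero scalar multiple of $F$ has coefficients in $\sum C\theta_i$. The field $CK(\theta)$ is finitely generated over $CK$, so it meets $C\Omega$ in a finite extension of $CK$. Thus restriction identifies $\Gal(C\Omega(\theta)/CK(\theta))$ with an open subgroup $\cG'$ of $\cG$. This group fixes $F$ and preserves the subfield $\Omega(\theta)$ of $k$.

Put $R_N=Z-M_N$ and $F_N(X)=F(M_N+X)$. Up to a scalar, $F_N$ is the only nonzero polynomial over $\cF$ which vanishes at $R_N$ and has all its monomials at most $X^\alpha$. A nonzero multiple of $F_N$ has coefficients in the $C$-span of $O(N^\Delta)$ elements $\xi_i\in\Omega(\theta)$, which we take to be $C$-linearly independent. So the $O(N^\Delta)$ elements $\xi_iR_N^\beta$, with $X^\beta\le X^\alpha$, are linearly dependent over $C$. They form a tuple in $\cR$ of norm $O(q^{-N})$. By Lemma~\ref{wronskian} they satisfy a nontrivial $C$-linear relation $(c_{i\beta})$ of projective norm $O(N^\Delta q^{-N})$.

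The polynomial $\sum c_{i\beta}\xi_iX^\beta$ is nonzero, so it is a scalar multiple of $F_N$. For $\sigma\in\cG'$, it follows that $F(\sigma M_N+X)$ is a scalar multiple of $\sum c_{i\beta}\sigma(\xi_i)X^\beta$. The former polynomial is monic, and $\sigma(\xi_i)\in k$. Therefore
\begin{equation}
\label{decay}
\text{the coefficient vector of $F(\sigma M_N+X)$ has norm $O(N^\Delta q^{-N})$.}
\end{equation}

First take $\sigma=1$. Since $F(Z+X)=F_N(R_N+X)$ for every $N$, letting $N\to\infty$ shows that $F(Z+X)\in k[X]$. Write $F(Y+X)=\sum_\beta F^{[\beta]}(Y)X^\beta$. For $\beta\ne0$, the polynomial $F^{[\beta]}(Y)-F^{[\beta]}(Z)$ has coefficients in $\cF$ and vanishes at $Z$, and all its monomials are smaller than $Y^\alpha$. So it is zero. Hence
$$F(Y+X)=F(Y)+\lambda(X)\qquad\text{with }\lambda\in k[X].$$
Setting $Y=0$ gives $\lambda=F-F(0)$, so $\lambda$ is nonzero and additive. Finally, for any $\sigma\in\cG'$ we have $\lambda(\sigma M_N-Z)=F(\sigma M_N)$, whose norm tends to zero by \eqref{decay}.
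\end{proof}

We now construct approximations of divisible points.

\begin{lemma}
\label{approximation}
Let $P\in\phi_a(\cL^g)$ with $\|P\|<\infty$. Then $P\in\cR^g$, and there are a sequence $(M_N)$ approximating $P$ and points $P_e\in\cR^g$, for $e\in\mathbb N$, such that:
\begin{itemize}
\item[(i)] $\phi_{t^e}(P_e)-P\in k^g$;
\item[(ii)] if $\sigma\in\cG$ satisfies $\sigma(U)=(1+\phi_b\phi_t^{-e})U$, with $b\in A$ and $e>\deg b$, then $\sigma M_N\in\cR^g$ and $\|\sigma M_N-P-\phi_b(P_e)\|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
We may treat each coordinate separately, so let $g=1$ and $P=\phi_a(Q)$. Then $\hhat(Q)=q^{-r\deg a}\hhat(P)=o(H)$. The poles of $P$ are among those of $Q$ and of the coefficients of $\phi_t$, so $P\in\cR$.

Choose an infinite integer $\ell\le\frac12\deg a$ which grows so slowly that $q^{r\ell}$, and the heights of the coefficient vectors of all $\phi_f$ with $f\in A^*$ and $\deg f\le\ell$, are at most $H^{1/2}$. Write $a=t^\ell a_1+a_0$ with $\deg a_0<\ell$, and put
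$$\nu=r\ell,\qquad Y=\phi_{a_1}(Q),\qquad P_e=\phi_{t^{\ell-e}}(Y).$$
Since $\hhat(\phi_{a_0}(Q))\le q^{-r\ell}\hhat(P)$, assertion (i) holds. Moreover $q^\nu h(Y)=h(P)+o(H)$. So the poles of $Y$ form a small set, and $P_e\in\cR$. It also follows that for $\deg f\le\ell$, the terms of $\phi_f$ of $\tau$-degree at most $\nu-N$ contribute to $\phi_f(Y)$ an element of norm at most $q^{-N}\|P\|$.

Since $\phi_{t^\ell}=U\tau^\nu U^{-1}$, the remaining terms of $\phi_{t^\ell}(Y)$ add up to
$$M_N=\sum_{i+j<N}u_i\,(v_jY)^{q^{\nu-i-j}}.$$
The factors $(v_jY)^{q^{\nu-i-j}}$ lie in $C\cap\cR$. Hence $(M_N)$ approximates $P$. These factors are fixed by $\sigma$, so $\sigma M_N\in\cR$ is obtained by applying to $Y$ the terms of $\tau$-degree greater than $\nu-N$ in
$$\sigma(U)\tau^\nu U^{-1}=\phi_{t^\ell+bt^{\ell-e}}.$$
This proves (ii).
\end{proof}

\begin{prop}
\label{onescale}
Let $P\in\phi_a(\cL^g)$ with $\|P\|<\infty$. Suppose that $\mu(P)\notin k$ for every nonzero $\mu\in E^g$. Then the coordinates of $P$ are algebraically independent over $\cF$.
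\end{prop}

\begin{proof}
Suppose not. Take $(M_N)$ from Lemma~\ref{approximation}, then $\lambda$ and $\cG'$ from Proposition~\ref{additive}, and then $e_0$ from Fact~\ref{homothety}. Since $\lambda$ is additive, Lemma~\ref{approximation}(ii) gives
$$\lambda(\phi_b(P_e))\in k\qquad\text{whenever }e\ge e_0+\deg b.$$
Let $B=\bigcap_{b\in A}\ker(\lambda\phi_b)$. This is a proper closed subgroup stable under $\phi(A)$, and finitely many $b$ suffice to define it. So for large $e$ the coset $P_e+B$ is defined by equations over $k$, and therefore has a point over $\overline k$. By Lemma~\ref{submodules}, some nonzero $\mu\in E^g$ vanishes on $B$. Then $\mu(P_e)$ is algebraic over $k$, and so lies in $k$. By Lemma~\ref{approximation}(i) we get $\mu(P)\in k$, a contradiction.
\end{proof}

Next we let the scale vary. Call $P\in\phi_a(\cL^g)$ \emph{free} if $1+d(L)=o(h(\mu(P)))$ for every nonzero $\mu\in E^g$.

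\begin{prop}
\label{free}
The coordinates of a free point are algebraically independent over $\Omega$.
\end{prop}

\begin{proof}
We use induction on $g$, the case $g=0$ being empty. Take the scale $H=h(P)$. The $E$-module $\{\mu\in E^g:\mu(P)\in k\}$ has rank $s<g$, since otherwise $P$ would be algebraic over $k$, whereas $\|P\|=1$. Choose $E$-linearly independent $\mu_1,\dots,\mu_g\in E^g$ of which the first $s$ lie in this module, and put
\begin{equation}
\label{split}
P^-=(\mu_1(P),\dots,\mu_s(P)),\qquad P^+=(\mu_{s+1}(P),\dots,\mu_g(P)).
\end{equation}
Both points have coordinates in $\phi_a(\cL)$. The point $P^-$ is free, so its coordinates are algebraically independent over $\Omega$. The point $P^+$ satisfies the hypothesis of Proposition~\ref{onescale}, so its coordinates are algebraically independent over $k\supset\Omega(P^-)$. Thus $\Omega(P)$ has transcendence degree $g$ over $\Omega$.
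\end{proof}

For the rest of this section, $L$ is an ordinary finite separable extension of $K$ and $a\in A$.

\begin{cor}
\label{standard}
For each nonzero $F\in K[X_1,\dots,X_g]$ there are an integer $n$ and a finite set $\Lambda\subset E^g\setminus\{0\}$ with the following property. For every $L$, if $\deg a\ge n$ and $P\in\phi_a(L^g)$ is a zero of $F$, then $h(\mu(P))\le n(1+d(L))$ for some $\mu\in\Lambda$.
\end{cor}

\begin{proof}
Exhaust $E^g\setminus\{0\}$ by an increasing sequence of finite sets $\Lambda_n$. If every pair $(n,\Lambda_n)$ had a counterexample, their ultraproduct would be a free zero of $F$.
\end{proof}

To obtain uniformity we use a determinant which eliminates the coefficients of $V$. This device goes back to work of Bombieri, Mueller and Zannier \cite{BM, BZ}.

\begin{lemma}
\label{uniform}
For all $m,\delta\ge1$ there are an integer $n$, a finite set $\Lambda\subset E^m\setminus\{0\}$, and numbers $c(L)$ with the following property. Suppose that $\deg a\ge n$, and that a nonzero polynomial over $\Kbar$ of degree at most $\delta$ vanishes on $S\subset\phi_a(L^m)$. Then $S$ is covered by at most $c(L)$ fibers of maps in $\Lambda$.
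\end{lemma}

\begin{proof}
Let $s=\binom{m+\delta}{m}$, and let $\mathbf X_1,\dots,\mathbf X_s$ be $m$-tuples of variables. The polynomial $\det(\mathbf X_i^\beta)_{i\le s,\,|\beta|\le\delta}$ is nonzero, depends only on $m$ and $\delta$, and vanishes on $S^s$. Apply Corollary~\ref{standard} to it, and let $\Lambda$ be the set of nonzero blocks $\mu_i\in E^m$ of the resulting vectors in $E^{ms}$. These are defined over a fixed finite extension of $K$. By Northcott's theorem, there is a list of $c(L)$ nontrivial equations
$$\mu_1(P_1)+\dots+\mu_s(P_s)=\xi,\qquad\mu_i\in\Lambda\cup\{0\},$$
independent of $a$ and $S$, such that each point of $S^s$ satisfies one of them.

Suppose that $S$ is not covered by $c(L)$ fibers of maps in $\Lambda$. Then we can choose $P_1,\dots,P_s\in S$ in turn, so that $P_i$ violates each equation whose last nonzero block is the $i$-th. The resulting point of $S^s$ satisfies none of the equations, a contradiction.
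\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For each algebraic submodule $B\subset\bG_a^g$ we prove the assertion for the sets $S=V\cap B\cap\phi_a(L^g)$, with $n$, $\mathcal B$ and $c(L)$ allowed to depend on $B$. The theorem is the case $B=\bG_a^g$. We use induction on $m=\dim B$, the case $m=0$ being clear. If $B\subset V$, then $B$ itself covers $S$. So assume that some equation $f$ of $V$ does not vanish identically on $B$.

Fix a coordinate projection $\pi:B\to\bG_a^m$ with finite kernel; it is a finite surjective morphism. The norm of $f|_B$ under $\pi$ is a nonzero polynomial vanishing on $\pi(S)\subset\phi_a(L^m)$, and its degree is bounded in terms of $B$ and $\Delta$. By Lemma~\ref{uniform}, if $\deg a$ is large in terms of $B$ and $\Delta$, then $S$ is covered by fibers of the maps $\mu\pi:B\to\bG_a$, where $\mu$ runs over a fixed finite set. The number of these fibers is bounded in terms of $B$, $\Delta$ and $L$.

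Each fiber of $\mu\pi$ is a union of a fixed number of translates of the identity component $B_\mu$ of $\ker(\mu\pi)$, which is an algebraic submodule of dimension $m-1$. If such a translate contains a point $\gamma\in S$, then its intersection with $S$ is
$$\gamma+\big((V-\gamma)\cap B_\mu\cap\phi_a(L^g)\big).$$
The variety $V-\gamma$ is again defined by equations of degree at most $\Delta$. We conclude by applying the inductive hypothesis to the finitely many $B_\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{consequences}]
In (i), the set $V\cap\phi_a(L^g)$ has at most $c(L)$ points. Each fiber of $\phi_a$ on $L^g$ is no larger than the torsion submodule of $L^g$, which is finite by Northcott's theorem. For (ii), apply Theorem~\ref{main} to $V-\gamma$, where $\gamma$ runs over representatives of $\Gamma/(\Gamma\cap\phi_a(L^g))$. For Conjecture~\ref{denis}, first enlarge $K$ so that $\Gamma\subset K^g$, and then use (ii) and the finiteness of $\Gamma/\phi_a(\Gamma)$.
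\end{proof}

\section{Further extensions}
\label{further}

We first allow a different Drinfeld module on each coordinate, as in \cite{GT}. In that setting submodules no longer account for all the special subvarieties, even for torsion points \cite{Demangos}, so we remove translates of arbitrary algebraic subgroups.

\begin{theorem}
\label{products}
Let $\phi_1,\dots,\phi_g$ be Drinfeld modules of generic characteristic over $K$, and let $\Delta\ge1$. There is an integer $n$ with the following property. Let $L/K$ be finite and separable. Let $V\subset\bG_a^g$ be defined over $L$ by equations of degree at most $\Delta$, and let $h(V)$ be the height of the tuple of their coefficients. Let $P\in V$ have $i$-th coordinate in $(\phi_i)_{a_i}(L)$, where $\deg a_i\ge n$ for all $i$. Then either $P+B\subset V$ for an algebraic subgroup $B$ of positive dimension, or
$$h(P)\le n\,(1+d(L)+h(V)).$$
\end{theorem}

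\begin{proof}
We may assume that there are at most $\binom{g+\Delta}{g}$ equations. Take an ultraproduct of counterexamples with $n\to\infty$, and use the scale $H=h(P)$. Then $V$ is defined over $k$. Applying Lemma~\ref{approximation} to each coordinate gives a sequence $(M_N)$ approximating $P$; put $R_N=P-M_N$. Let $I\subset\cF[X]$ be the ideal of $P$, and let $W\subset V$ be its zero set in $(\Kbar^*)^g$. Choose $\delta$ such that $I$ is generated by its part $I_\delta$ of degree at most $\delta$.

As in the proof of Proposition~\ref{additive}, the space $\{F(M_N+X):F\in I_\delta\}$ has an $\cF$-basis with coefficients in the $C$-span of $O(N^\delta)$ elements $\xi_i\in k$. So it is spanned by the polynomials arising from the $C$-linear relations among the $\xi_iR_N^\beta$ with $|\beta|\le\delta$. By Lemma~\ref{wronskian}, it has a basis whose coefficient vectors have projective norm $O(N^\delta q^{-N})$. Substituting $R_N+X$ for $X$, we see that the same holds for the $\cL$-span of $\{F(P+X):F\in I_\delta\}$. This last space does not depend on $N$. Hence its Pl\"ucker vector has projective norm zero, and it has a basis in $k[X]$.

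Thus $B=W-P$ is defined by equations over $k$. The set $\{x:x+B\subset W\}$ is therefore defined by equations over $\cF$. It contains $P$, so it contains $W$. This says that $B+B\subset B$, and since we are in characteristic $p$, it follows that $B$ is a subgroup. Some coordinate of $P$ lies outside $k$, and by the case $g=1$ of Proposition~\ref{onescale} it is transcendental over $\cF$. So $\dim B>0$.

We have found a subgroup $B$ of positive dimension, defined by equations of degree at most $\delta$, with $P+B\subset V$. The existence of such a subgroup is a first order condition in algebraically closed fields. So it holds for almost all of our counterexamples, a contradiction.
\end{proof}

Our last result concerns ramified covers.

\begin{theorem}
\label{simple}
Assume that $K/\Fq(t)$ is separable. Let $F\in K[X_1,\dots,X_g]$ be nonconstant and squarefree, and suppose that the hypersurface $F=0$ is not invariant under translation by a nonzero algebraic submodule. Then there are an integer $n$ and a finite set $\Lambda\subset E^g\setminus\{0\}$ with the following property. If $L/K$ is finite and separable, $\deg a\ge n$, and $P\in\phi_a(L^g)$, then either $F(P)$ has a simple zero at a place of $L$, or $h(\mu(P))\le n(1+d(L))$ for some $\mu\in\Lambda$.

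In particular, for every $m\ge2$, the $L$-rational points are not Zariski dense on the hypersurface $y^m=F(\phi_a(x_1),\dots,\phi_a(x_g))$.
\end{theorem}

For the proof we return to the ultrapower setting of Section~\ref{proofs}. We take $z=t$ and write $x'=\partial^{(1)}x$. We need two lemmas.

\begin{lemma}
\label{jets}
Under the hypotheses of Proposition~\ref{onescale}, the $2g$ entries of $(P,P')$ are algebraically independent over $\cF$. For a free point $P$, they are algebraically independent over $\Omega$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by the induction used for Proposition~\ref{free}. For the first, let $\phi_b'$ be obtained by differentiating the coefficients of $\phi_b$. The formula
$$\Phi_b(x,y)=(\phi_b(x),\,by+\phi_b'(x))$$
defines an action of $A$ on $\bG_a^{2g}$, and $\Phi_b(x,x')=(\phi_b(x),\phi_b(x)')$. By (N2), the sequence $(M_N,M_N')$ approximates $(P,P')$. The action of $\cG$ commutes with differentiation, so Lemma~\ref{approximation}(ii) may also be differentiated.

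Suppose that $(P,P')$ is algebraically dependent over $\cF$. The proof of Proposition~\ref{onescale} then gives a proper closed subgroup $B\subset\bG_a^{2g}$, stable under $\Phi(A)$, such that $(P_e,P_e')+B$ has a point over $\overline k$ for large $e$. By Lemma~\ref{submodules} and the hypothesis on $P$, the group $B$ surjects onto the first factor $\bG_a^g$.

The closed subgroup $\{y:(0,y)\in B\}$ is therefore proper. It is stable under the scalars in $A$, hence under all scalars, so a nonzero linear form $y\mapsto\sum c_iy_i$ vanishes on it. Then $\chi(x)=\sum c_iy_i$, for $(x,y)\in B$, is a well-defined homomorphism with closed graph. So some $p$-power of $\chi$ is an additive polynomial. On a coordinate axis with $c_i\ne0$, stability under $\Phi_t$ gives
$$\chi(\phi_t(x))-t\chi(x)=c_i\phi_t'(x)=c_ix+(\text{higher terms}).$$
Let $\gamma x^{p^j}$, with $j\in\mathbb Z$, be the lowest term of $\chi$ on this axis. If $j<0$, the left side has the nonzero term $\gamma(t^{p^j}-t)x^{p^j}$. If $j\ge0$, it has no linear term. Both cases are impossible.
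\end{proof}

The second lemma is a bound for common zeros, in the spirit of the Wronskian estimates of Corvaja and Zannier \cite{CZ}. The spaces $T_j$ in its proof are Steinmetz's device for moving coefficients \cite{Steinmetz}, and the orders of differentiation are chosen as in St\"ohr-Voloch \cite{SV}.

\begin{lemma}
\label{gcd}
Suppose that $(M_N)$ approximates $Z\in\cR^m$, where $m\ge2$, and that the entries of $Z$ are algebraically independent over $\cF$. If $G_1,G_2\in k[X]$ are nonzero and coprime, then the set $\Sigma$ of common zeros of $G_1(Z)$ and $G_2(Z)$ is small.
\end{lemma}

\begin{proof}
Fix $N$ and a large $\delta$, and write $M=M_N$ and $R=Z-M$. The space of polynomials of degree at most $\delta$ has dimension $D=\binom{m+\delta}{m}$. Its intersection $I$ with the ideal $(G_1,G_2)$ has codimension $\kappa=O(\delta^{m-2})$. For a polynomial $\Psi$ of degree at most $\delta$, the condition
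\begin{equation}
\label{ideal}
\Psi(X-M)\in I\otimes_k\cL
\end{equation}
consists of $\kappa$ linear equations. Their coefficients are polynomials over $k$ in $M$ of degree at most $\delta$. Write each of these coefficients as $\sum_ic_i\theta_i$, with $c_i\in C$ and with one list of $C$-linearly independent elements $\theta_i\in k$. By Lemma~\ref{wronskian} and Cramer's rule, each $c_i$ is a $k$-linear combination of hyperderivatives of the coefficient. So the tuple of all the $c_i$ has norm at most $\delta\|M\|$.

Let $T_j$ be the $C$-span of the monomials of degree at most $j$ in the $\theta_i$. Its dimension grows at most polynomially, so we can choose $j$ with $\dim T_{j+1}\le2e$, where $e=\dim T_j$. Take bases of these two spaces consisting of monomials, and call the first one $\xi_1,\dots,\xi_e$. The coordinates of the products $\theta_i\xi_l$ lie in $C\cap k$, again by Cramer's rule. The polynomials $\Psi$ with coefficients in $T_j$ which satisfy \eqref{ideal} form a subspace $\mathcal S\subset C^{eD}$ defined by at most $2e\kappa$ equations. Its dimension $s$ and its Pl\"ucker vector $(\pi_J)$, normalized to have an entry equal to $1$, therefore satisfy
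$$s\ge e(D-2\kappa),\qquad\|(\pi_J)\|\le2e\kappa\delta\|M\|.$$

The map $\Psi\mapsto\Psi(R)$ is injective on $\mathcal S$, because the entries of $R$ are algebraically independent over $\cF$. Let $f=(f_1,\dots,f_s)$ be the image of a basis with Pl\"ucker vector $(\pi_J)$. By Lemma~\ref{wronskian} the rows $\partial^{(i)}f$ span $\cL^s$. Keep each row which is independent of the earlier ones, and let $W\ne0$ be the determinant of the rows kept. By Leibniz's rule, replacing $f$ by $yf$ multiplies this determinant by $y^s$. By the Cauchy-Binet formula, $W=\sum_J\pi_JW_J$, where the $W_J$ are $s\times s$ minors formed from hyperderivatives of the $\xi_lR^\beta$. Thus $\|(W_J)\|\le s\delta\|R\|$, and at every place
\begin{equation}
\label{everywhere}
w(W)\ge\min_Jw(\pi_J)+\min_Jw(W_J).
\end{equation}

Write each member of a reduced echelon basis of $I$ as $A_1G_1+A_2G_2$ with $A_1,A_2\in k[X]$. Outside a small set of places, we have $\delta_w=0$, and $Z$, $M$, the $\xi_l$ and the coefficients of all these $A_1,A_2$ are integral. Let $w\in\Sigma$ be such a place. If $\Psi\in\mathcal S$ has $w$-integral coordinates, then $\Psi(X-M)$ is a $w$-integral combination of the echelon basis, so $w(\Psi(R))\ge1$. Choose $J$ with $w(\pi_J)$ minimal. The basis of $\mathcal S$ which is the identity matrix in the columns $J$ has $w$-integral coordinates, and the corresponding determinant is $\pm W/\pi_J$. Divide the images of this basis by a uniformizer and apply Lemma~\ref{derivatives}. We obtain
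\begin{equation}
\label{gain}
w(W)\ge\min_Jw(\pi_J)+s.
\end{equation}

By \eqref{everywhere}, \eqref{gain} and the product formula, the standard part of $\wt(\Sigma)/H$ is at most
$$\frac{2\kappa\delta}{D-2\kappa}\,\|M_N\|+\delta\,\|Z-M_N\|.$$
Let $N\to\infty$, and then $\delta\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple}]
As in Corollary~\ref{standard}, it suffices to show that $F(P)$ has a simple zero when $P\in\phi_a(L^g)$ is free. We have $F(P)\ne0$ by Proposition~\ref{free}. Take $H=h(P)$, define $P^\pm$ by \eqref{split}, and put $Z^\pm=(P^\pm,(P^\pm)')$. The entries of $Z^-$ lie in $k$. By Lemma~\ref{jets}, they are algebraically independent over $\Omega$, and those of $Z^+$ are algebraically independent over $\cF$. Also $(Z^-,Z^+)=\Theta(P,P')$ for an additive polynomial map $\Theta=(\Theta^-,\Theta^+)$ over $\Omega$.

We have $F(P)'=\widetilde F(P,P')$, where
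$$\widetilde F(X,Y)=F^\partial(X)+\sum_i\frac{\partial F}{\partial X_i}\,Y_i$$
and $F^\partial$ is obtained by differentiating the coefficients. The polynomials $F$ and $\widetilde F$ are coprime. Indeed, a common irreducible factor $F_1\in K[X]$ would divide $\widetilde F_1$, since $F$ is squarefree. Normalizing one coefficient of $F_1$ to be $1$, we would get $\widetilde F_1=0$, and then $F_1$ would be a $p$-th power.

We first show that the multiple zeros of $F(P)$ form a small set. The image of $\{F=\widetilde F=0\}$ under $\Theta$ has codimension at least two, so two nonzero coprime polynomials $G_1,G_2$ over $\Omega$ vanish on it. By the Nullstellensatz, a power of each $G_i\circ\Theta$ lies in $(F,\widetilde F)$. Hence, outside a small set of places, a multiple zero of $F(P)$ is a common zero of the $G_i(Z^-,Z^+)$. The polynomials $G_i(Z^-,\cdot)$ over $k$ are nonzero and coprime, so Lemma~\ref{gcd} applies to $Z^+$ and proves the claim.

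Next we show that $\zeta=F(P)'/F(P)$ does not lie in $k$. If it did, then comparing transcendence degrees would show that $\zeta$ is algebraic over $\Omega(Z^-)$. Since $(P,P')$ is generic over $\Omega$, the rational function $\widetilde F/F$ would be algebraic over the field generated by the components of $\Theta^-$. It would then be invariant under the identity component of $\ker\Theta^-$. The linear parts of $\mu_1,\dots,\mu_s$ are independent, so this group projects onto the identity component $B$ of $\bigcap_{i\le s}\ker\mu_i$. Looking at the poles of $\widetilde F/F$, we would find that $F=0$ is invariant under $B$. This contradicts the hypothesis, because $\dim B\ge g-s>0$.

A logarithmic differential has only simple poles. So $h(\zeta)$ is at most the weight of the set of zeros and poles of $F(P)$, plus $\sum_w\wt(w)\delta_w$. Since $\|\zeta\|>0$ and $F(P)\in\cR$, the set of zeros of $F(P)$ is not small. Therefore one of them is simple.

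For the last assertion of the theorem, note that an $m$-th power has no simple zero. By Northcott's theorem, every $L$-rational point of the hypersurface then satisfies one of finitely many equations $\mu(\phi_a(x))=\xi$.
\end{proof}

\end{document}
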